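\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{examples}[theorem]{Examples}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\Q{\mathbb{Q}}
\def\T{\mathbb{T}}
\def\K{\mathcal{K}}
\def\B{\mathcal{B}}
\def\Rel{\mathcal{R}}
\def\Path{\mathcal{T}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\lsp}{\operatorname{span}}

\begin{document}
\title[$3$-graph models for classifiable algebras]{\boldmath{$3$-graph models for stably finite\\ classifiable $C^*$-algebras}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every unital stably finite classifiable $C^*$-algebra of real rank zero is stably isomorphic to the $C^*$-algebra of a row-finite $3$-graph. A $2$-graph suffices when $K_1$ is torsion-free, but not in general. The groupoids of our graphs are principal, and we deduce that a unital stably finite classifiable algebra has a diagonal with Cantor spectrum if and only if it has real rank zero. For algebras with finitely many extremal traces, real rank zero is also necessary for the existence of a graph model of any rank.
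\end{abstract}

\maketitle

\section{Introduction}

The simple $C^*$-algebra of a directed graph is either AF or purely infinite, and its $K_1$-group is free. The $k$-graphs of Kumjian and Pask \cite{KP} escape both restrictions. Pask, Raeburn and Weaver \cite{PRW} used two-dimensional subshifts to build $2$-graphs whose algebras are Kirchberg algebras with torsion in $K_1$, and Pask, Raeburn, R{\o}rdam and Sims \cite{PRRS} built $2$-graphs whose algebras are simple A$\T$-algebras. These examples raise the question of which algebras in the Elliott classification have higher-rank graph models.

Here we answer this question for stably finite algebras of real rank zero: they all do. We call a $C^*$-algebra \emph{classifiable} if it is separable, simple, nuclear and $\mathcal{Z}$-stable, and satisfies the UCT. Our main result, Theorem~\ref{thm_main}, says that \emph{if $A$ is a unital stably finite classifiable algebra of real rank zero, then $A\otimes\K$ is the $C^*$-algebra of a $3$-graph, and of a $2$-graph if $K_1(A)$ is torsion-free}. Both $K$-groups may have torsion, the torsion subgroup of $K_0$ need not be a direct summand, and the trace simplex is arbitrary. The theorem also realises $A$ itself as the algebra of a principal groupoid on the Cantor set, with no twist.

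The stably finite graph models known before are much more special. Drinen \cite{Dr} realised the AF algebras up to Morita equivalence. The rank-two Bratteli diagrams of \cite{PRRS} give A$\T$-algebras whose two $K$-groups are torsion-free and have the same rank, and further direct limits were obtained from coverings in \cite{KPS}. Structural questions are studied in \cite{ES,Pask}. More is known about groupoid models. Putnam \cite{Pu} constructed equivalence relations on the Cantor set for which $K_0$ is any noncyclic simple dimension group and $K_1$ is any countable torsion-free group. Deeley, Putnam and Strung \cite{DPS} obtained torsion by breaking orbits in spaces of positive dimension. Li \cite{Li} found a diagonal in every stably finite classifiable algebra, but in general his groupoids carry a twist and their unit spaces have positive dimension. We do not consider purely infinite algebras, for which models can be found in \cite{Sp,EvSi,DPS2}.

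Our strategy is to produce the $K$-groups without regard to positivity, and then to hide them on a set which no trace can see. We start with a product of $2$-graphs which has the right $K_1$-group and the right torsion in $K_0$. Its infinite paths form a closed invariant subset of the space of all paths, in which the finite paths are dense and have finite orbits. We take two copies of this larger space and identify them away from the infinite paths. The resulting algebra is residually finite-dimensional, and the original $K$-groups sit inside its $K$-theory as infinitesimals. We then pass to a simple direct limit in which the finite orbits carry all the traces. The doubling is modelled on the splitting interval algebras of \cite{JS} and on Putnam's use of two embeddings of a Bratteli diagram \cite{Pu}, and the direct limit is of the kind introduced by Goodearl \cite{Go} and Dadarlat \cite{Da}. The points which need care are keeping exact control of the ordered $K_0$-group, and staying within the class of $3$-graph groupoids.

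Section~\ref{s_prelim} records the results we quote. In \S\ref{s_cocycles} we show that an ample groupoid comes from an $(l+1)$-graph whenever it has a $\Z^l$-valued cocycle whose skew product is AF (Theorem~\ref{thm_cocycle}). This lets us work with groupoids and never check the associativity of factorisation rules. In \S\ref{s_ladders} we construct the $2$-graphs from which we start, and in \S\ref{s_blocks} we carry out the doubling. The direct limit is built in \S\ref{s_cstaralgs}.

In \S\ref{s_class} we examine the hypotheses of the main theorem. We show that a unital stably finite classifiable algebra has a diagonal with Cantor spectrum exactly when it has real rank zero. If its extremal traces form a totally disconnected space, then real rank zero is also equivalent to the existence of a $k$-graph model for some $k$ (Theorem~\ref{thm_converse}). Finally we show that rank three is needed whenever $K_1$ has torsion and the two $K$-groups have different ranks (Theorem~\ref{thm_rank}).

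\subsection*{Notation}
We take $0\in\N$, write $\{e_i\}$ for the usual basis of $\Z^k$, and write $|m|$ for the sum of the coordinates of $m\in\Z^k$. The compact operators on $\ell^2(\N)$ are denoted by $\K$, and the full equivalence relation on a set $P$ by $\Rel(P)$. If $U$ is a compact open set of units in a groupoid $G$, then $G|_U$ is the reduction of $G$ to $U$, and $[U]$ is the class of the projection $1_U$ in $K_0(C^*(G))$. We call $U$ \emph{full} if it meets every orbit.

\section{$k$-graphs and groupoids}\label{s_prelim}

A \emph{$k$-graph} is a countable category $\Lambda$ with a functor $d:\Lambda\to\N^k$ such that, whenever $d(\lambda)=m+n$, the path $\lambda$ factors uniquely as $\mu\nu$ with $d(\mu)=m$ and $d(\nu)=n$. All our $k$-graphs are row-finite and have no sources: each set $v\Lambda^n$ of paths with range $v$ and degree $n$ is finite and nonempty. An action $\sigma$ of $\N^k$ by local homeomorphisms of a space $X$ has a groupoid
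\[
G(X,\sigma)=\{(x,m-n,y):\sigma^m x=\sigma^n y\}.
\]
The groupoid $G_\Lambda$ of $\Lambda$ is that of the shifts on the infinite path space $\Lambda^\infty$. It is amenable, and $C^*(\Lambda)\cong C^*(G_\Lambda)$ is nuclear and satisfies the UCT \cite{KP}.

In a $2$-graph we call the edges of degree $e_1$ blue and those of degree $e_2$ red. Define endomorphisms of the free abelian group $\Z\Lambda^0$ by $Bv=\sum_{e\in v\Lambda^{e_1}}s(e)$ and $Rv=\sum_{e\in v\Lambda^{e_2}}s(e)$. They commute, and conversely two directed graphs on the same vertex set for which these maps commute are the blue and red graphs of some $2$-graph \cite[\S6]{KP}. Put $N=\ker(1-B)$ and $C=\coker(1-B)$. Evans's formulas \cite[Proposition~3.16]{E} give
\begin{gather}
K_0(C^*(\Lambda))\cong\coker\big((1-R)|_C\big)\oplus\ker\big((1-R)|_N\big),\label{eqn_K0}\\
0\to\coker\big((1-R)|_N\big)\to K_1(C^*(\Lambda))\to\ker\big((1-R)|_C\big)\to0,\label{eqn_K1}
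\end{gather}
where the second line is exact, and the projection at $v$ corresponds to the class of $v$ in the first summand of \eqref{eqn_K0}.

By an \emph{ample groupoid} we mean a second countable, locally compact, Hausdorff \'etale groupoid with totally disconnected unit space. It is \emph{principal} if all its isotropy groups are trivial. We use reduced $C^*$-algebras, so the regular representations at any dense set of units form a faithful family. Two ample groupoids are \emph{equivalent} if their pullbacks along surjective local homeomorphisms from a common space are isomorphic \cite[\S3]{FKPS}. Equivalence preserves principality, amenability and the stable isomorphism class of the $C^*$-algebra.

An ample groupoid $G$ is \emph{AF} if it is principal and every compact subset lies in a compact open subgroupoid. Then $C^*(G)$ is AF, and $K_0(C^*(G))$ is the quotient of $C_c(G^{(0)},\Z)$ by the elements $1_{r(W)}-1_{s(W)}$, where $W$ is a compact open bisection \cite[\S5]{FKPS}. For a continuous cocycle $c:G\to\Z^l$, the \emph{skew product} is $G\times\Z^l$, with $(g,a)$ going from $(s(g),a+c(g))$ to $(r(g),a)$. We call $c$ an \emph{AF cocycle} if the skew product is AF.

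A compact principal ample groupoid has orbits of bounded size, so each of its compact open subsets generates a compact open subgroupoid. Hence AF cocycles restrict to AF cocycles on open subgroupoids. It is immediate from the definition that they are also preserved by adding coboundaries, by disjoint unions, by increasing unions of open subgroupoids, and by pulling back to $G\ltimes X$ when the anchor map $X\to G^{(0)}$ is proper. If $c$ and $c'$ are AF cocycles on $G$ and $G'$, then so are $(c,c')$ on $G\times G'$, $(c,0)$ on $G$, and $c$ on $G\times\Rel(P)$ for countable $P$.

We use the following results from the classification theory.
\begin{itemize}
\item[(C1)] Two unital stably finite classifiable algebras of real rank zero are isomorphic if their invariants $(K_0,K_0^+,[1],K_1)$ are isomorphic. This is the real rank zero case of the classification theorem \cite{GLN,EGLN,TWW,CETWW}; see also \cite{CGSTW}.
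\item[(C2)] Let $A$ be unital, stably finite and classifiable, with trace simplex $T(A)$. A nonzero element of $K_0(A)$ is positive if and only if it is strictly positive on every trace. The algebra $A$ has real rank zero if and only if the image of $K_0(A)$ in $\Aff T(A)$ is dense \cite{Ro04}.
\item[(C3)] A simple unital algebra $A$ has \emph{tracial rank zero} if, for every finite $F\subset A$, $\varepsilon>0$ and nonzero $a\geq0$, there is a nonzero finite-dimensional subalgebra $C$ with identity $z$ such that $\|zx-xz\|<\varepsilon$ and $\operatorname{dist}(zxz,C)<\varepsilon$ for $x\in F$, and $1-z$ is Cuntz subequivalent to $a$. Such an algebra is stably finite, has real rank zero and has weakly unperforated $K_0$ \cite{Lin}. If it is separable, nuclear and infinite-dimensional, then it is $\mathcal Z$-stable \cite{MS}.
\end{itemize}
Finally, suppose that a countable torsion-free group maps onto a dense subgroup of $\Aff S$ for a Choquet simplex $S$, and is ordered by strict positivity on $S$. Then it is a simple dimension group \cite{EHS}, and hence is the direct limit of a sequence of groups $\Z^{r}$ whose connecting matrices have strictly positive entries. We call such a sequence a \emph{positive presentation}. In a positive presentation every basis vector has nonzero image, and every nonzero positive element is eventually represented by a vector with strictly positive entries.

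\section{Cocycles and $k$-graphs}\label{s_cocycles}

An AF groupoid is described by a Bratteli diagram. The next theorem says that each coordinate of an AF cocycle costs one more colour.

\begin{theorem}\label{thm_cocycle}
Suppose that $G$ is an ample groupoid and $c:G\to\Z^l$ is an AF cocycle. Then there is an $(l+1)$-graph $\Lambda$ such that $G_\Lambda$ is equivalent to $G$ and $C^*(\Lambda)\cong C^*(G)\otimes\K$. In particular, $G$ is amenable.
\end{theorem}

\begin{proof}
We number the colours $0,\dots,l$. Let $\alpha_0$ be the identity automorphism of the skew product, and for $i\geq1$ let $\alpha_i$ be translation by $e_i$. Choose nonempty compact open subgroupoids $\mathcal H_n$, $n\in\N$, which cover the skew product and satisfy $\alpha_i(\mathcal H_n)\subset\mathcal H_{n+1}$ for all $i$. The orbit space $X_n$ of $\mathcal H_n$ is compact, metrisable and totally disconnected, and the quotient map $\mathcal H_n^{(0)}\to X_n$ is a local homeomorphism. So the $\alpha_i$ induce local homeomorphisms $\sigma_i:X_n\to X_{n+1}$, and these give an action $\sigma$ of $\N^{l+1}$ on $X:=\bigsqcup_nX_n$.

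Consider $y=(x,a)\in\mathcal H_n^{(0)}$, $\bar y=(\bar x,\bar a)\in\mathcal H_{\bar n}^{(0)}$ and $p=(p_0,p')\in\Z\times\Z^l$. The triple $([y],p,[\bar y])$ belongs to $G(X,\sigma)$ if and only if $|p|=\bar n-n$ and there is an arrow $g\in G$ from $\bar x$ to $x$ with $c(g)=\bar a-a-p'$. Indeed, if $g$ exists, write $p=m-\bar m$ with $m,\bar m\in\N^{l+1}$, and add to both a multiple of $e_0$ so large that the corresponding arrow of the skew product lies in $\mathcal H_{n+|m|}$. The converse is clear. Since the skew product is principal, $g$ and $p$ determine each other. This correspondence is multiplicative, and it is a homeomorphism because the $\mathcal H_n$ are open. Thus $G$ and $G(X,\sigma)$ have isomorphic pullbacks to $\bigsqcup_n\mathcal H_n^{(0)}$.

Next we choose finite partitions $P_n$ of $X_n$ into nonempty clopen sets, recursively, so that
\begin{itemize}
\item[(i)] each $\sigma_i\sigma_j$, and hence each $\sigma_i$, is injective on every $v\in P_n$; and
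\item[(ii)] $\sigma_i(v)$ is a union of members of $P_n$ for every $v\in P_{n-1}$.
\end{itemize}
An \emph{edge of colour $i$} from $w\in P_n$ to $v\in P_{n-1}$ is the restriction of $(\sigma_i|_v)^{-1}$ to $w$, defined when $w\subset\sigma_i(v)$. Fix a metric on $X$. Conditions (i) and (ii) survive refining $P_n$, so when choosing $P_n$ we may also arrange that
\begin{itemize}
\item[(iii)] every composite of edges defined on a member of $P_n$ has image of diameter less than $1/n$.
\end{itemize}

Let $\Lambda'$ be the category whose objects are the members of the $P_n$ and whose morphisms are the composites of edges, with degree given by counting colours. (We regard composites as equal when they are the same map and have the same degree.) By (i) and (ii), the composites from $w$ to $v$ of an edge of colour $i$ and an edge of colour $j$, in either order, consist of the single map $(\sigma_i\sigma_j|_v)^{-1}|_w$ if $w\subset\sigma_i\sigma_j(v)$, and otherwise there are none. So the colours in a composite can be put in any order. Once the order is fixed the edges are determined, because applying the $\sigma_i$ in turn to a point of the image shows which sets are visited. Thus $\Lambda'$ has the factorisation property. For each $v$ and $m$, the images of the morphisms in $v\Lambda'^{\,m}$ form a finite partition of $v$, so $\Lambda'$ is row-finite and has no sources.

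Each $x\in X$ now determines an infinite path, whose initial segment of degree $m$ is the morphism of degree $m$ whose image contains $x$. This map $X\to\Lambda'^{\,\infty}$ is continuous and intertwines $\sigma$ with the shifts. It is injective by (iii), and it maps each $v$ onto $v\Lambda'^{\,\infty}$ by compactness. Hence $G_{\Lambda'}\cong G(X,\sigma)$.

To make the algebra stable, let $\Lambda$ have vertices $\Lambda'^{\,0}\times\N$ and, for each $\lambda\in\Lambda'$ of nonzero degree and each $j\in\N$, a path $(\lambda,j)$ from $(s(\lambda),0)$ to $(r(\lambda),j)$. Then $G_\Lambda\cong G_{\Lambda'}\times\Rel(\N)$, and $C^*(\Lambda)\cong C^*(\Lambda')\otimes\K\cong C^*(G)\otimes\K$.
\end{proof}

\section{Ladders}\label{s_ladders}

A \emph{ladder} is a $2$-graph $\Gamma$ whose vertex set is a disjoint union of finite sets $V_0,V_1,\dots$, such that every edge with range in $V_n$ has source in $V_{n+1}$, and every vertex outside $V_0$ is the source of a blue edge. We call $n$ the \emph{level} of the vertices in $V_n$.

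\begin{prop}\label{prop_ladder}
Suppose that $L_0$ and $L_1$ are countable abelian groups and $L_1$ is torsion-free. Then there is a ladder $\Gamma$ such that
\begin{itemize}
\item[\textnormal{(a)}] $K_i(C^*(\Gamma))\cong L_i$ for $i=0,1$;
\item[\textnormal{(b)}] $G_\Gamma$ is principal; and
\item[\textnormal{(c)}] for each vertex $w$ and each $t\in K_0(C^*(\Gamma))$, there is a finite set of blue paths, all with range $w$ and the same length, whose cylinder sets have classes adding up to $t$.
\end{itemize}
\end{prop}

The following lemma, and the dimension group we make from it, are taken from R{\o}rdam's construction of purely infinite algebras \cite{Ro95}. We include a proof for convenience.

\begin{lemma}\label{lem_module}
There is a countable torsion-free abelian group $M$ with an automorphism $\xi$ such that $\coker(1-\xi)\cong L_0$ and $\ker(1-\xi)\cong L_1$.
\end{lemma}

\begin{proof}
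Put $P=\Z[\xi^{\pm1}]$ and $P'=P[(1-\xi)^{-1}]$. The group $P'/P$ is free with basis $\{(1-\xi)^{-j}:j\geq1\}$. So $1-\xi$ is surjective on $M_1:=L_1\otimes(P'/P)$, with kernel $L_1$. Write $L_0=F_0/F_1$ with $F_0$ countable and free, and let $M_0=F_0\otimes P+F_1\otimes P'\subset F_0\otimes P'$. Then $1-\xi$ is bijective on $F_1\otimes P'$, and the quotient of $M_0$ by this submodule is $L_0\otimes P$. So $1-\xi$ is injective on $M_0$, with cokernel $L_0$. Take $M=M_0\oplus M_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop_ladder}]
Order $D:=\Q\oplus M$ by strict positivity of the first coordinate. This is a simple dimension group, and we fix a positive presentation of it. The order automorphism $\alpha=2\oplus\xi$ has $\coker(1-\alpha)\cong L_0$ and $\ker(1-\alpha)\cong L_1$.

To obtain (b) we build in towers of consecutive heights, as in the Rokhlin property. For $N\geq2$ let $Y_N=\Z/N\Z\sqcup\Z/(N+1)\Z$. Give $D^{Y_N}$ the automorphism which applies $\alpha$ and moves the summand labelled $j$ to the one labelled $j+1$. The positive endomorphisms
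\[
\phi=\tfrac1{2N}\oplus(-1)\quad\text{and}\quad\psi=\tfrac1{2(N+1)}\oplus1
\]
of $D$ commute with $\alpha$ and satisfy $N\phi+(N+1)\psi=1$. So the identity of $D$ factors as $D\to D^{Y_N}\to D$, where the first map has coordinates $\phi$ on $\Z/N\Z$ and $\psi$ on $\Z/(N+1)\Z$, and the second adds the coordinates. Both maps are equivariant. Concatenating the sequences
\begin{equation}\label{eqn_block}
D\to D^{Y_N}=D^{Y_N}=\cdots=D^{Y_N}\to D\qquad(N\text{ copies of }D^{Y_N})
\end{equation}
for $N=2,3,\dots$ gives an equivariant system $f_n:D_n\to D_{n+1}$ with limit $(D,\alpha)$. We write $\alpha$ for the automorphism of each $D_n$.

We now choose positive maps $\theta_n:\Z V_n\to D_n$ recursively, by taking a term of the positive presentation in each summand of $D_n$, and going further along the presentation as $n$ increases. Given $\theta_n$, we can go far enough that there are nonnegative matrices $B_n,R_n:\Z V_n\to\Z V_{n+1}$ with
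\[
\theta_{n+1}B_n=f_n\theta_n\quad\text{and}\quad\theta_{n+1}R_n=\alpha f_n\theta_n.
\]
The maps $B_nR_{n-1}$ and $R_nB_{n-1}$ have the same composite with $\theta_{n+1}$, and the image of $f_n\theta_n$ has a nonzero component in every summand. So by going further still we can arrange that $B_nR_{n-1}=R_nB_{n-1}$, that $\ker B_n=\ker f_n\theta_n$, and that $B_n$ has no zero row. Neither matrix has a zero column. Thus there is a ladder $\Gamma$ with $B=\bigoplus_n B_n$ and $R=\bigoplus_n R_n$.

The map $1-B$ is injective, and its cokernel is $\varinjlim(\Z V_n,B_n)$. The $\theta_n$ induce an order isomorphism $\theta$ of this limit onto $D$ which carries $R$ to $\alpha$. So (a) follows from \eqref{eqn_K0} and \eqref{eqn_K1}.

For (c), let $r>0$ be the first coordinate of $\theta(w)$. Choose $m\in M$ representing $t$, so that $(r/2,m)$ also represents $t$. Since $0<(r/2,m)<\theta(w)$, for large $j$ we have $(r/2,m)=\theta(a)$ for a vector $a$ with $0\leq a\leq B^jw$. For each vertex $v$, take $a_v$ of the blue paths of length $j$ from $v$ to $w$.

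For (b), suppose that $(x,n,x)\in G_\Gamma$ with $n\neq0$. Comparing levels shows that $|n|=0$, so we may assume that $n=(p,-p)$ with $p>0$. Then $\sigma^{pe_1}y=\sigma^{pe_2}y$ for every sufficiently far shift $y$ of $x$. Choose such a $y$ whose range lies at the level of the first copy of $D^{Y_N}$ in \eqref{eqn_block}, where $N>p$. Each vertex at the levels of these copies has a label in $Y_N$, and its image under $\theta_n$ is a nonzero positive element of the summand with that label. Hence, between these levels, passing from the range of an edge to its source preserves the label if the edge is blue and adds $1$ to it if the edge is red. So the ranges of $\sigma^{pe_1}y$ and $\sigma^{pe_2}y$ have different labels, which is a contradiction.
\end{proof}

We also need the \emph{path groupoid} $\Path_\Gamma$ of \cite{FMY}. Its unit space $W_\Gamma$ consists of the paths of all degrees in $(\N\cup\{\infty\})^2$. For $\mu\in\Gamma$, let $Z(\mu)$ be the set of paths which begin with $\mu$; these sets generate the ring of compact open subsets of $W_\Gamma$. The arrows are the triples $(\mu z,d(\mu)-d(\nu),\nu z)$ with $z\in W_\Gamma$. The set $\Gamma^\infty$ is closed and invariant, and the reduction to it is $G_\Gamma$. For a vertex $v$ we have
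\begin{equation}\label{eqn_point}
1_{\{v\}}=1_{Z(v)}-\sum_{\mu\in v\Gamma^{e_1}\cup v\Gamma^{e_2}}1_{Z(\mu)}+\sum_{\mu\in v\Gamma^{e_1+e_2}}1_{Z(\mu)}.
\end{equation}
The finite paths are isolated and dense in $W_\Gamma$, and their orbits are the sets $\Gamma v$. When $\Gamma$ is a ladder these orbits are finite, and $\bigcup_{v\in V_0}Z(v)$ is full.

\begin{prop}\label{prop_path}
Suppose that $\Gamma$ is a ladder and $G_\Gamma$ is principal. Then $\Path_\Gamma$ is principal, and $c(x,n,y):=n_2$ is an AF cocycle on $\Path_\Gamma$. The group $K_0(C^*(\Path_\Gamma))$ is free with basis $\{[Z(v)]:v\in\Gamma^0\}$, and $K_1(C^*(\Path_\Gamma))=0$.
\end{prop}

\begin{proof}
If $(x,n,x)\in\Path_\Gamma$, then $|n|=0$. If $d(x)_i$ is finite for some $i$, then $n_i=0$ too, and otherwise $x\in\Gamma^\infty$. In both cases $n=0$.

The skew product of $\Path_\Gamma$ is the path groupoid of the $2$-graph $\Gamma'=\Gamma\times_c\Z$, in which $(\mu,a)$ goes from $(s(\mu),a+d(\mu)_2)$ to $(r(\mu),a)$. For $v\in V_n$ put $\beta(v,a)=(n-a,a)$. Then $\beta$ is finite-to-one, and $d(\mu)=\beta(s(\mu))-\beta(r(\mu))$ for $\mu\in\Gamma'$. For a finite rectangle $F\subset\Z^2$, consider the arrows $(\mu z,d(\mu)-d(\nu),\nu z)$ for which $\beta$ maps $r(\mu)$, $r(\nu)$ and $s(\mu)$ into $F$. They form a compact open set. It is a subgroupoid, because a path which begins with both $\nu$ and $\nu'$ begins with a path of degree $d(\nu)\vee d(\nu')$, and $F$ is closed under $\vee$. These subgroupoids exhaust the skew product, so $c$ is an AF cocycle.

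The functions $1_{Z(\mu)}$ for $\mu\in\Gamma'$ span $C_c(W_{\Gamma'},\Z)$, because their span is closed under products. They are linearly independent, as we see by evaluating a linear relation at a shortest path which occurs in it. The relations defining $K_0$ are generated by $1_{Z(\mu)}\sim1_{Z(s(\mu))}$, so $K_0$ of the skew product is free on $\Gamma^0\times\Z$, with $\Z$ acting by translation. The crossed product by this action is Morita equivalent to $C^*(\Path_\Gamma)$, and the Pimsner--Voiculescu sequence gives the result.
\end{proof}

\section{Building blocks}\label{s_blocks}

Suppose that $O$ is a finite orbit of isolated points in a principal ample groupoid $\B$. Then $C^*(\B|_O)$ is a matrix algebra and a direct summand of $C^*(\B)$. So $O$ determines a rank function $K_0(C^*(\B))\to\Z$, which sends $[U]$ to $|U\cap O|$.

\begin{prop}\label{prop_block}
Suppose that $T$ and $L$ are countable abelian groups. Put $l=1$ if $L$ is torsion-free, and $l=2$ otherwise. Then there is a principal ample groupoid $\B$ with an AF cocycle $c_\B:\B\to\Z^l$ and the following properties.
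\begin{itemize}
\item[\textnormal{(B1)}] $\B^{(0)}$ contains a full compact open set, and distinct finite orbits $O_1,O_2,\dots$ of isolated points whose union is dense.
\item[\textnormal{(B2)}] $K_1(C^*(\B))\cong L$ and $K_0(C^*(\B))=J\oplus T$, where $J$ is free with a basis $p_1,p_2,\dots$ consisting of classes of compact open sets.
\item[\textnormal{(B3)}] The rank function $\epsilon_v$ of $O_v$ vanishes on $T$ and on $p_w$ for $w>v$, and $\epsilon_v(p_v)=1$. The class $q_v$ of a point of $O_v$ belongs to $p_v+\lsp\{p_w:w>v\}$.
\item[\textnormal{(B4)}] There are infinitely many $w$ such that every element of $p_w+T$ is the class of a compact open set.
\end{itemize}
\end{prop}

\begin{proof}
We first choose a groupoid $\mathcal G$ and a closed invariant set $Y$ of units. If $l=1$, let $\Gamma_0$ be a ladder from Proposition~\ref{prop_ladder} with $K$-groups $(T,L)$, and put $\mathcal G=\Path_{\Gamma_0}$ and $Y=\Gamma_0^\infty$. If $l=2$, let $\Gamma_0$, $\Gamma_1$ and $\Gamma_2$ be ladders with $K$-groups $(T,0)$, $(L,0)$ and $(0,\Z)$, and put
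\[
\mathcal G=\Path_{\Gamma_0}\sqcup(\Path_{\Gamma_1}\times\Path_{\Gamma_2}),\qquad
Y=\Gamma_0^\infty\sqcup(\Gamma_1^\infty\times\Gamma_2^\infty).
\]
By Proposition~\ref{prop_path}, $\mathcal G$ is principal and has an AF cocycle with values in $\Z^l$. By the K\"unneth formula, $Q:=C^*(\mathcal G|_Y)$ has $K$-groups $(T,L)$, with all of $K_0(Q)$ coming from $\Gamma_0$. Similarly $E:=C^*(\mathcal G)$ has $K_1(E)=0$, and $J:=K_0(E)$ is free on the classes of the sets $Z(v)$ for $v\in\Gamma_0^0$ and, if $l=2$, the sets $Z(v_1)\times Z(v_2)$ for $(v_1,v_2)\in\Gamma_1^0\times\Gamma_2^0$. The same indices label the orbits of finite paths. We enumerate the indices in order of nondecreasing level, where the level of a pair is the sum of the levels of its entries.

Now let
\[
\B=\{(g,i,j)\in\mathcal G\times\Rel(\{1,2\}):i=j\text{ or }s(g)\notin Y\}.
\]
This is an open subgroupoid, so it is principal and inherits an AF cocycle. The orbits of finite paths miss $Y$, and their products with $\{1,2\}$ are the orbits $O_v$ required in (B1). The two copies of the set of paths with range at level $0$ form a full compact open set.

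With $I=\ker(E\to Q)$, we have
\[
C^*(\B)=\begin{pmatrix}E&I\\I&E\end{pmatrix}\subset M_2(E).
\]
Let $\iota$ be this inclusion, and let $\pi:C^*(\B)\to Q$ take the image of the lower right entry. The upper left copy of $E$ is a full corner in $\ker\pi$, and $\iota_*$ is a left inverse for the map $K_*(E)\to K_*(C^*(\B))$ induced by this corner. So the boundary maps of the extension $\pi$ vanish, and
\[
(\iota_*,\pi_*):K_*(C^*(\B))\to K_*(E)\oplus K_*(Q)
\]
is an isomorphism. For a compact open $U\subset\mathcal G^{(0)}$, it sends $[U\times\{1\}]$ to $([U],0)$ and $[U\times\{2\}]$ to $([U],[U\cap Y])$. This proves (B2), with the $p_v$ represented in the first copy.

The rank functions factor through $\iota_*$, so they vanish on $T$. In a ladder, $|Z(w)\cap\Gamma v|=|w\Gamma v|$ is $1$ if $v=w$, and otherwise is zero unless $v$ has higher level than $w$. Together with \eqref{eqn_point}, and the products of these statements when $l=2$, this gives (B3).

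Finally, let $w\in\Gamma_0^0$ and $t\in T$. Proposition~\ref{prop_ladder}(c) gives a compact open $U\subset Z(w)$ with $[U\cap Y]=t$. The set $((Z(w)\setminus U)\times\{1\})\cup(U\times\{2\})$ has class $p_w+t$, which proves (B4).
\end{proof}

\section{The $C^*$-algebras}\label{s_cstaralgs}

\begin{theorem}\label{thm_main}
Suppose that $A$ is a unital stably finite classifiable $C^*$-algebra of real rank zero. Put $k=2$ if $K_1(A)$ is torsion-free, and $k=3$ otherwise. Then there are a minimal principal ample groupoid $G$ whose unit space is a Cantor set, and a $k$-graph $\Lambda$ whose groupoid is equivalent to $G$, such that
\[
A\cong C^*(G)\quad\text{and}\quad A\otimes\K\cong C^*(\Lambda).
\]
\end{theorem}

For the rest of the section we fix $A$. We write $H=K_0(A)$, and let $T$ be the torsion subgroup of $H$. For $h\in H$, we put $\|h\|=\sup_{\tau\in T(A)}|\tau(h)|$, and write $h>0$ if $h$ is positive and nonzero. By (C2), $H$ has elements $h>0$ of arbitrarily small norm; if $h>0$, then $h+h'>0$ whenever $\|h'\|$ is small enough; and $H/T$ is a simple dimension group.

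We fix the groupoid $\B$ given by Proposition~\ref{prop_block} for $T$ and $L=K_1(A)$. By (B3), the subgroup of $J\oplus T$ on which $\epsilon_1,\dots,\epsilon_n$ vanish is $J_n\oplus T$, where $J_n=\lsp\{p_w:w>n\}$. The \emph{tail}
\[
x^{(n)}:=x-\sum_{v\leq n}\epsilon_v(x)q_v
\]
of $x\in J\oplus T$ lies in this subgroup. We first map $J\oplus T$ into $H$ in a way which makes tails negligible.

\begin{lemma}\label{lem_kappa}
There is a homomorphism $\kappa:J\oplus T\to H$ which is the identity on $T$, has $\kappa(p_v)>0$ and $\kappa(q_v)>0$ for all $v$, and satisfies $\|\kappa(p_n)\|\to0$ and $\|\kappa(x^{(n)})\|\to0$ for every $x$.
\end{lemma}

\begin{proof}
Write $q_v=p_v+\sum_{w>v}a_{vw}p_w$ and $p_v^{(n)}=\sum_{w>n}b_{vnw}p_w$. Choose $\kappa(p_w)>0$ recursively, with norm at most $2^{-w}$, and so small that
\[
|b_{vnw}|\,\|\kappa(p_w)\|\leq2^{-w}\quad\text{and}\quad
|a_{vw}|\,\|\kappa(p_w)\|\leq2^{-w}\min_\tau\tau(\kappa(p_v))
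\]
for all $v,n<w$. Then $\kappa(q_v)>0$, and $\|\kappa(p_v^{(n)})\|\leq2^{-n}$ for $n\geq v$.
\end{proof}

Let $\B_n$ be the product of $\Rel(\N)$ with the reduction of $\B$ to the complement of $O_1\cup\dots\cup O_n$. Its $K$-groups are $J_n\oplus T$ and $L$. A compact open set whose class lies in $J_n\oplus T$ misses $O_1,\dots,O_n$, and so can be regarded as a subset of $\B_n^{(0)}$. By a \emph{copy} of a compact open subset of $\B_n^{(0)}$ we mean a translate in the $\N$-coordinate, and we use copies to form disjoint unions. For $m\geq n$ we write $U^{(m)}=U\cap\B_m^{(0)}$, so that $[U^{(m)}]=[U]^{(m)}$.

A \emph{stage} of \emph{depth} $n$ is a groupoid
\begin{equation}\label{eqn_stage}
G=\B_n|_U\sqcup\bigsqcup_{e\in E}\Rel(P_e),
\end{equation}
where $U$ is compact, open and full, and $E$ and the $P_e$ are nonempty finite sets. We call the second term the \emph{finite part}, and also write $e$ for a minimal projection in $C^*(\Rel(P_e))$. Then
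\[
K_0(C^*(G))=(J_n\oplus T)\oplus\Z^E\quad\text{and}\quad K_1(C^*(G))=L.
\]
A \emph{marking} of $G$ is a homomorphism $\kappa_G:K_0(C^*(G))\to H$ which agrees with $\kappa$ on $J_n\oplus T$ and has $\kappa_G(e)>0$ for $e\in E$.

\begin{lemma}\label{lem_positive}
Suppose that $G$ is a marked stage and $(x,f)\in K_0(C^*(G))$. If the integers $\epsilon_v(x)$ and $f(e)$ are nonnegative and not all zero, then $\kappa_G(x,f)>0$. In particular, $\kappa_G[p]>0$ for every nonzero projection $p$ over $C^*(G)$.
\end{lemma}

\begin{proof}
We have
\[
\kappa_G(x,f)=\Big(\kappa_G(f)+\sum_{v\leq m}\epsilon_v(x)\kappa(q_v)\Big)+\kappa(x^{(m)}).
\]
The bracket is nondecreasing in $m$ and eventually $>0$, and the last term tends to $0$ in norm. The final statement holds because the finite orbits give a faithful family of representations.
\end{proof}

We use two operations on the stage \eqref{eqn_stage}. To \emph{split} $G$ to depth $m\geq n$, we replace $U$ by $U^{(m)}$, and count the orbits $U\cap(O_v\times\N)$ for $n<v\leq m$ in the finite part. This changes neither the groupoid nor $\kappa_G$. The new minimal projections have classes $q_v$, so $\kappa_G$ is still a marking.

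To \emph{enlarge} $G$, we choose compact open sets $U_e\subset\B_n^{(0)}$ for $e\in E$, which may be empty, and a nonnegative integer matrix $M:\Z^E\to\Z^{E'}$ with no zero row or column. We put
\[
U'=U\sqcup\bigsqcup_{e\in E}(P_e\times U_e),\qquad
P'_{e'}=\bigsqcup_{e\in E}P_e\times\{1,\dots,M_{e'e}\},
\]
where $P_e\times U_e$ stands for $|P_e|$ copies of $U_e$. These define a stage $G'$ of depth $n$. There is a continuous surjection $G'^{(0)}\to G^{(0)}$ which is the identity on $U$ and is the first coordinate on the other pieces. The groupoid $G$ acts on $G'^{(0)}$ along this map, with $\Rel(P_e)$ moving only the first coordinate, and $G\ltimes G'^{(0)}$ is an open subgroupoid of $G'$. So we have a unital embedding $C^*(G)\to C^*(G')$. It induces the identity on $K_1=L$, and on $K_0$ it induces
\begin{equation}\label{eqn_map}
(x,f)\mapsto\Big(x+\sum_{e\in E}f(e)[U_e],\ Mf\Big).
\end{equation}
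Markings of $G$ and $G'$ are therefore compatible exactly when
\begin{equation}\label{eqn_compatible}
\kappa_G(e)=\kappa[U_e]+\kappa_{G'}(Me)\quad\text{for all }e\in E.
\end{equation}

\begin{lemma}\label{lem_limit}
Suppose that $G_0,G_1,\dots$ are stages, each obtained from the previous one by splitting or enlarging. Then $\varinjlim C^*(G_i)\cong C^*(G)$ for a principal ample groupoid $G$ which has compact unit space and an AF cocycle with values in $\Z^l$.
\end{lemma}

\begin{proof}
We form the limit as in \cite{Li}. Each $G_i$ acts on $X:=\varprojlim G_j^{(0)}$, and $G_i\ltimes X$ is an open subgroupoid of $G_{i+1}\ltimes X$. The union $G$ of these groupoids is ample and principal. Pulling back along $G_i\ltimes X\to G_i$ gives compatible embeddings $C^*(G_i)\to C^*(G)$. Their images have dense union, because every compact open subset of $X$ is pulled back from some $G_j^{(0)}$.

Call a cocycle on a stage \emph{standard} if it differs by a coboundary from the one which is $c_\B$ on $\B_n|_U$ and $0$ on the finite part. Standard cocycles are AF cocycles. Splitting does not change which cocycles are standard, because every cocycle on a finite principal groupoid is a coboundary. When we enlarge, a standard cocycle on $G_i$ pulls back to the restriction of a standard cocycle on $G_{i+1}$: pull back the function defining the coboundary, and note that $c_\B$ vanishes on the arrows between copies. Thus we can choose standard cocycles which agree on the groupoids $G_i\ltimes X$, and together they define an AF cocycle on $G$.
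\end{proof}

The next proposition is the main step. The part $\B_n$ of a stage is carried along by the identity map, so the unwanted classes in $J_n$ have to be cancelled by classes coming from the finite part. This is possible because they are detected by the finite orbits.

\begin{prop}\label{prop_step}
Suppose that $G$ is a marked stage as in \eqref{eqn_stage}, that $y\in\ker\kappa_G$, and that $h\in H$ satisfies $h>0$. Then finitely many operations produce a compatibly marked stage $G'$ of greater depth, with finite part indexed by $E'$, such that
\begin{itemize}
\item[\textnormal{(a)}] $y$ maps to $0$ in $K_0(C^*(G'))$;
\item[\textnormal{(b)}] $h\in\kappa_{G'}(\N^{E'})+T$;
\item[\textnormal{(c)}] every $e\in E$ is a full projection in $C^*(G')$; and
\item[\textnormal{(d)}] there is a nonzero central projection $z\in C^*(G)$ such that $zC^*(G)$ is finite-dimensional, and $1-z$ is subequivalent in $C^*(G')$ to every $e\in E$.
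\end{itemize}
\end{prop}

\begin{proof}
Call an integer vector \emph{balanced} if it is zero or has entries of both signs. A balanced vector is annihilated by a homomorphism to $\Z$ which is strictly positive on every basis vector.

\emph{Step 1: removing the component of $y$ in $J_n$.} Write $y=(j+t,f)$ with $j\in J_n$ and $t\in T$. Lemma~\ref{lem_positive}, applied to $\pm y$, shows that the integers $f(e)$ and $\epsilon_v(j)$ are either all zero or take both signs. Choose $n_1>n$ so that $j\in\lsp\{p_w:n<w\leq n_1\}$, and so that the vector $f_1$ with entries $f(e)$ for $e\in E$ and $\epsilon_v(j)$ for $n<v\leq n_1$ is balanced. Let $E_1=E\sqcup\{n+1,\dots,n_1\}$ be its index set, and choose $\ell:\Z^{E_1}\to\Z$ with $\ell(f_1)=0$ and $\ell(e)\geq1$ for all $e$.

By (B3), the functions $\epsilon_v$ for $n<v\leq n_1$ map $\lsp\{p_w:n<w\leq n_1\}$ isomorphically onto $\Z^{n_1-n}$. Let $\{j_v\}$ be the dual basis, and put $j_e=0$ for $e\in E$. Then
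\[
j=\sum_{e\in E_1}f_1(e)j_e.
\]
Write $j_e=[Y_e^+]-[Y_e^-]$ with $Y_e^\pm$ compact open in $\B_n^{(0)}$, and let $W=U\sqcup\bigsqcup_eY_e^+$. For each $e\in E_1$, the element $\ell(e)[W]-j_e$ is the class of a compact open set $W_e$ which contains a copy of $U$. Moreover,
\begin{equation}\label{eqn_cancel}
\sum_{e\in E_1}f_1(e)[W_e]=\ell(f_1)[W]-j=-j.
\end{equation}

The sets $W_e$ are now fixed. By Lemma~\ref{lem_kappa}, we can choose $m\geq n_1$ so large that $\kappa_G(e)-\kappa([W_e]^{(m)})>0$ for all $e\in E_1$, where $\kappa_G(v)$ means $\kappa(q_v)$. Split $G$ to depth $m$, and let $E_2\supset E_1$ index the finite part. Then enlarge, taking $M$ to be the identity, $U_e=W_e^{(m)}$ for $e\in E_1$, and $U_e=\emptyset$ for the other $e$. By the choice of $m$, \eqref{eqn_compatible} defines a marking $\kappa_2$ on the resulting stage. By \eqref{eqn_map} and \eqref{eqn_cancel}, the image of $y$ has the form $(t,f_2)$ with $f_2\in\Z^{E_2}$.

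Let $z\in C^*(G)$ be the identity of the finite part after splitting to depth $m$. Then $1-z$ is the characteristic function of $U^{(m)}$, and for $e\in E$ the set $U_e$ contains a copy of $U^{(m)}$. This gives (d). It also shows that the image of each $e\in E$ generates an ideal containing the algebra of the $\B_m$-part.

\emph{Step 2: removing the rest of $y$.} Since $\kappa_2(f_2)=-t$ vanishes on all traces, $f_2$ is balanced. Choose $\ell':\Z^{E_2}\to\Z$ with $\ell'(f_2)=0$ and $\ell'(e)\geq1$ for all $e$. Choose $w>m$ as in (B4), and so large that
\[
g_e:=\kappa_2(e)-\ell'(e)\kappa(p_w)>0\quad\text{for all }e\in E_2.
\]
Then $\sum_ef_2(e)g_e=-t\in T$. So if we go far enough along a positive presentation of $H/T$, we find a term $\rho:\Z^{E'}\to H/T$ and a matrix $M:\Z^{E_2}\to\Z^{E'}$ with strictly positive entries such that
\[
\rho(Me)=g_e+T\ \text{ for }e\in E_2,\qquad Mf_2=0,\qquad h+T\in\rho(\N^{E'}).
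\]
Lift $\rho$ to a homomorphism $\kappa':\Z^{E'}\to H$, and put $t_e=g_e-\kappa'(Me)\in T$. Since $\ell'(e)\geq1$, (B4) gives compact open sets $U_e\subset\B_m^{(0)}$ with $[U_e]=\ell'(e)p_w+t_e$. Enlarge using these sets and $M$, and call the result $G'$. Then $\kappa'$ defines a marking of $G'$ which satisfies \eqref{eqn_compatible}, and (b) holds.

By \eqref{eqn_map}, the image of $y$ is $(t+\sum_ef_2(e)t_e,\,0)$. This element lies in $T$, on which $\kappa_{G'}$ is injective, and $\kappa_{G'}$ annihilates it. So it is zero, and we have (a). Because $M$ has no zero entry, each $e\in E$ has a nonzero component in every summand of the finite part of $G'$. Together with the end of Step~1, this gives (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Take a full compact open set $U\subset\B^{(0)}$, and choose $n$ so that $u:=[1_A]-\kappa([U]^{(n)})>0$. Let $G_0$ be the disjoint union of $\B_n|_{U^{(n)}}$ and one point $e$, marked by $\kappa_{G_0}(e)=u$. Then $\kappa_{G_0}[1]=[1_A]$. Apply Proposition~\ref{prop_step} repeatedly to obtain marked stages $G_i$, with finite parts indexed by $E_i$. All the groups involved are countable. So we can arrange that every $h>0$ is used at some step, and that every element of every $\ker\kappa_{G_i}$ has its image used as $y$ at some later step.

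By Lemma~\ref{lem_limit}, $A':=\varinjlim C^*(G_i)$ is the algebra of a principal ample groupoid $G$ with compact unit space and an AF cocycle into $\Z^{k-1}$. Theorem~\ref{thm_cocycle} gives a $k$-graph $\Lambda$ with $G_\Lambda$ equivalent to $G$ and $C^*(\Lambda)\cong A'\otimes\K$. In particular, $A'$ is separable and nuclear, and satisfies the UCT. It is infinite-dimensional because $C^*(G_0)$ is.

Suppose that $b\in C^*(G_i)$ is nonzero. Then $b$ is nonzero in the representation on some finite orbit. The depths tend to infinity, and the matrices $M$ have no zero column, so $b$ has a nonzero component in the finite part of $C^*(G_j)$ for all large $j$. Hence the ideal generated by $b$ contains some $e\in E_j$, which is full by (c). A nonzero ideal of $A'$ meets some $C^*(G_i)$ nontrivially, so $A'$ is simple. It follows that $G$ is minimal and that its unit space is a Cantor set.

Next, let $F\subset A'$ be finite, let $\varepsilon>0$, and let $a\in A'$ be positive of norm one. Choose a positive $a'\in C^*(G_i)$ with $\|a-a'\|<1/4$. Then $b:=(a'-1/2)_+$ is nonzero and Cuntz subequivalent to $a$. By the previous paragraph, for every large $j$ some $e\in E_j$ is Cuntz subequivalent to $b$. Choose such a $j$ for which each element of $F$ is within $\varepsilon/2$ of $C^*(G_j)$, and let $z\in C^*(G_j)$ be as in (d). Then $zC^*(G_j)$ satisfies the conditions in (C3). So $A'$ has tracial rank zero, and is a stably finite classifiable algebra of real rank zero.

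It remains to compare the invariants. The connecting maps are the identity on $K_1$, so $K_1(A')\cong K_1(A)$. The markings induce a homomorphism $\kappa_\infty:K_0(A')\to H$ with $\kappa_\infty[1]=[1_A]$. It is injective by (a). Its image contains $T$, so it is surjective by (b). It is positive by Lemma~\ref{lem_positive}. If $h>0$, then by (b) some positive multiple of $h$ lies in $\kappa_{G_i}(\N^{E_i})$ for some $i$. So a positive multiple of $\kappa_\infty^{-1}(h)$ is positive and nonzero, and weak unperforation implies that $\kappa_\infty^{-1}(h)$ is positive. Thus $\kappa_\infty$ is an order isomorphism, and (C1) gives $A'\cong A$.
\end{proof}

\section{Implications for the classification}\label{s_class}

We first ask how far real rank zero is necessary. Recall from \cite{Ku} that a \emph{diagonal} in a $C^*$-algebra is the subalgebra $C_0(G^{(0)})$ in a realisation of the algebra as $C^*_r(G,\Sigma)$, where $\Sigma$ is a twist over a principal \'etale groupoid $G$.

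\begin{theorem}\label{thm_converse}
For a unital stably finite classifiable $C^*$-algebra $A$, the following are equivalent.
\begin{itemize}
\item[\textnormal{(a)}] $A$ has real rank zero.
\item[\textnormal{(b)}] $A\otimes\K$ is the algebra of a $3$-graph with principal groupoid.
\item[\textnormal{(c)}] $A$ has a diagonal whose spectrum is a Cantor set.
\end{itemize}
If the extreme boundary of $T(A)$ is totally disconnected, for example if it is finite, then they are also equivalent to
\begin{itemize}
\item[\textnormal{(d)}] $A$ is stably isomorphic to the algebra of a $k$-graph for some $k$.
\end{itemize}
\end{theorem}

The implications leading to (a) rest on a standard divisibility argument. Here a groupoid is \emph{effective} if the interior of its isotropy is its unit space.

\begin{lemma}\label{lem_rr0}
Suppose that $G$ is an effective ample groupoid, and that $A=C^*_r(G,\Sigma)$ is unital, stably finite and classifiable. If the traces of $A$ are determined by their restrictions to $C(G^{(0)})$, then $A$ has real rank zero.
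\end{lemma}

\begin{proof}
Since $A$ is simple and infinite-dimensional, $G$ is minimal and its orbits are infinite. Let $S\subset\Aff T(A)$ be the closed subgroup generated by the functions $\tau\mapsto\tau(1_U)$ for clopen $U\subset G^{(0)}$. Fix $U$ and $N\geq1$. There is a nonempty clopen set $W$ with $N$ disjoint translates, and then $\tau(1_W)\leq1/N$ for all $\tau$. By minimality, $U$ is a finite disjoint union of translates of clopen subsets of $W$. So $[U]=\sum_jm_j[W_j]$ for some clopen partition $\{W_j\}$ of $W$, and $\sum_j\lfloor m_j/2\rfloor[W_j]$ is within $1/N$ of $\frac12[U]$ on every trace. Thus $S$ is closed under halving, and hence is a real subspace. It contains the constants and separates the traces, so it is all of $\Aff T(A)$. Now apply (C2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_converse}]
Theorem~\ref{thm_main} shows that (a) implies (b) and (c); if the cocycle $c$ in its proof takes values in $\Z$, we apply Theorem~\ref{thm_cocycle} to $(c,0)$ to get a $3$-graph. Clearly (b) implies (d).

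In a principal ample groupoid, a compact open bisection containing no units is a finite disjoint union of bisections whose range and source are disjoint. Every trace vanishes on the functions supported in such a bisection, so traces are determined on the diagonal. Thus (c) implies (a), by Lemma~\ref{lem_rr0}.

Now suppose that $A$ is stably isomorphic to $C^*(\Lambda)$. Then $C^*(\Lambda)$ is simple, so $G_\Lambda$ is effective \cite{RobS}. For a vertex $v$, the corner $A_v=s_vC^*(\Lambda)s_v$ is the algebra of the reduction of $G_\Lambda$ to $v\Lambda^\infty$. It is unital, stably finite and classifiable, and it suffices to show that it has real rank zero. Under hypothesis (b) this follows from the previous paragraph. Under hypothesis (d), note that the extreme boundaries of $T(A_v)$ and $T(A)$ are homeomorphic. The gauge action of the connected group $\T^k$ acts continuously on this totally disconnected space, and so fixes it pointwise. Hence every trace $\tau$ on $A_v$ is gauge-invariant, and $\tau(s_\mu s_\nu^*)=0$ when $d(\mu)\neq d(\nu)$. When $d(\mu)=d(\nu)$ and $\mu\neq\nu$, the range and initial projections of $s_\mu s_\nu^*$ are orthogonal, and again $\tau(s_\mu s_\nu^*)=0$. So Lemma~\ref{lem_rr0} applies.
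\end{proof}

We next show that the rank in Theorem~\ref{thm_main} cannot be lowered in general. The \emph{rank} of an abelian group $L$ is the dimension of $L\otimes\Q$.

\begin{theorem}\label{thm_rank}
Suppose that $A$ is a unital stably finite classifiable algebra of real rank zero. The least $k$ for which $A$ is stably isomorphic to the algebra of a $k$-graph is
\begin{itemize}
\item[\textnormal{(a)}] $1$ if $A$ is AF;
\item[\textnormal{(b)}] $2$ if $A$ is not AF and $K_1(A)$ is torsion-free; and
\item[\textnormal{(c)}] $3$ if $K_1(A)$ has torsion and $K_0(A)$ and $K_1(A)$ have different ranks.
\end{itemize}
\end{theorem}

\begin{proof}
Every AF algebra is stably isomorphic to a graph algebra \cite{Dr}, and a simple graph algebra is AF or purely infinite \cite{BPRS}. In view of Theorem~\ref{thm_main}, it remains to prove that if $\Lambda$ is a $2$-graph and $C^*(\Lambda)$ is simple and stably finite, then either $K_1(C^*(\Lambda))$ is torsion-free or the two $K$-groups have the same rank. We use the notation of \eqref{eqn_K0} and \eqref{eqn_K1}.

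If the blue graph has no cycle, then its $C^*$-algebra is AF. So its $K$-groups $C$ and $N$ are torsion-free and zero respectively, and \eqref{eqn_K1} shows that $K_1(C^*(\Lambda))$ is torsion-free.

Suppose that there is a blue cycle $\mu$. Since $s_{r(\mu)}$ is finite, it equals $s_\mu s_\mu^*$, and so $\mu$ is the only path in $r(\mu)\Lambda^{d(\mu)}$. Thus
\[
S=\{v\in\Lambda^0:B^pv=v\text{ for some }p\geq1\}
\]
is nonempty. We claim that $S$ is hereditary. Suppose that $B^pv=v$, and let $a$ be $Bv$ or $Rv$. Then $a$ is a nonnegative vector and $B^pa=a$. Because $\Lambda$ has no sources, the entries of $B^pw$ add up to at least $1$ for every vertex $w$. So $B^p$ sends each vertex in the support of $a$ to a single vertex, and it permutes this finite support. Hence the support lies in $S$, as claimed.

By simplicity, the algebra of the $2$-graph $S\Lambda$ is a full corner of $C^*(\Lambda)$, so we may assume that $S=\Lambda^0$. Then $B$ permutes the vertices with finite orbits. The natural map $N\to C$ commutes with $R$, and becomes an isomorphism after tensoring with $\Q$. Now \eqref{eqn_K0} and \eqref{eqn_K1} show that the two $K$-groups have the same rank.
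\end{proof}

\begin{examples}
(1) Every simple unital infinite-dimensional A$\T$-algebra of real rank zero is stably isomorphic to the algebra of a $2$-graph. This removes the restriction on the $K$-groups in \cite{PRRS}.

(2) The crossed product of a free minimal action of $\Z^d$ on the Cantor set is classifiable \cite{Sz}, and it has a diagonal with Cantor spectrum. So it is stably isomorphic to the algebra of a $3$-graph, however large $d$ is. This applies in particular to free minimal $d$-dimensional subshifts.

(3) The stably finite classifiable algebra with the ordered $K_0$-group and trace of $M_{2^\infty}$, and with $K_1=\Z/2\Z$, has a $3$-graph model but no $2$-graph model.

(4) The Jiang--Su algebra has a unique trace and does not have real rank zero, so it has no $k$-graph model for any $k$.
\end{examples}

\begin{remark}
Our results leave two cases open. When $K_1(A)$ has torsion and the two $K$-groups have the same rank, the least rank of a model is $2$ or $3$, and we have not decided which. Also, there are simple stably finite $2$-graph algebras which do not have real rank zero \cite{PRRS}, so some hypothesis on the traces is needed for the last part of Theorem~\ref{thm_converse}. The proof of that theorem shows that a classifiable example of this kind must have a nontrivial continuous family of extremal traces, but we do not know exactly which invariants occur.
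\end{remark}

\end{document}
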